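\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{maintheorem}{Theorem}
\newtheorem{conjecture}[maintheorem]{Conjecture}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbH}{\mathbb H}
\newcommand{\cU}{\mathcal U}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\id}{\mathbf 1}
\newcommand{\var}{\operatorname{Var}}
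\newcommand{\trel}{T_{\mathrm{rel}}}
\newcommand{\Et}{\mathbb E_\mu(\tau_0)}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\rev}[1]{[\![#1]\!]}

\begin{document}

\title[Universality for KCM in arbitrary dimension]{Universality for kinetically constrained spin models in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a kinetically constrained model (KCM) on $\Z^d$, a site may be resampled only when one of finitely many prescribed sets of nearby sites is empty. The divergence of the time scales as the density $q$ of empty sites vanishes has been classified in two dimensions, but in higher dimensions it was known only for a few specific constraints.

We carry out the classification for every update family in every dimension. For a critical family of resistance $r$, the relaxation time and the mean infection time are both $(r-1)$-fold iterated exponentials of $q^{-\Theta(1)}$. This proves a conjecture of Balister, Bollob\'as, Morris and Smith. For a supercritical family they are $q^{-\Theta(1)}$ if the stable directions lie in a hyperplane, and $\exp(\Theta(\log^2 q))$ otherwise. Our contribution is the upper bounds. Their proof is self-contained, and is based on moving zonotopes and on reversible pebbling. It also gives a short proof of the upper bound in the universality theorem for bootstrap percolation.
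\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Kinetically constrained models (KCM) are spin systems that physicists devised to explain the slowing down of liquids near the glass transition. Their equilibrium is a product measure, and all of the slowness is caused by a local constraint on the dynamics. We refer to the monograph~\cite{HT} for the physical background and the mathematical theory.

A KCM on $\Z^d$ is determined by a density $q\in(0,1)$ and an \emph{update family} $\cU$, which is a finite non-empty collection of finite non-empty subsets of $\Z^d\setminus\{0\}$, called \emph{rules}. Every site is either empty (or \emph{infected}) or occupied. At rate one, each site $x$ is offered a fresh state, which is empty with probability $q$. It accepts the offer if $x+X$ is entirely empty for some rule $X$. The basic problem is to determine how two time scales of the stationary process diverge as $q\to0$: the relaxation time $\trel$, and the mean $\Et$ of the first time at which the origin is empty.

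If infected sites are never allowed to heal, one obtains the monotone automaton called $\cU$-bootstrap percolation. Cancrini, Martinelli, Roberto and Toninelli~\cite{CMRT} showed that this automaton governs the ergodicity of the KCM. They also bounded the time scales of the KCM by the exponential of a power of its critical length.

In two dimensions much more is known. Building on the classification of bootstrap percolation in~\cite{BSU,BDMS}, Martinelli, Morris and Toninelli~\cite{MMT} proved upper bounds for all families that are not subcritical. These are $q^{-O(1)}$ or $\exp(O(\log^2q))$ for supercritical families, and $\exp(q^{-O(1)})$, with explicit exponents, for critical ones. The correct exponents and logarithmic corrections were then found in~\cite{MaMaT,HMaT,HMT1,HM,Har}.

In higher dimensions, bootstrap percolation was classified by Balister, Bollob\'as, Morris and Smith~\cite{BBMSlower,BBMSupper,BBMSsub} in terms of an integer $r\in\{1,\dots,d+1\}$, the \emph{resistance} of $\cU$. For critical families, which are those with $2\le r\le d$, they deduced that $\Et\ge\exp_{(r-1)}(q^{-c})$, where $\exp_{(k)}$ is the $k$-fold iterated exponential. They conjectured that this is sharp up to the value of $c$; see Section~1.1 of either~\cite{BBMSlower} or~\cite{BBMSupper}. The general upper bound of~\cite{CMRT} is larger by a whole exponential. To our knowledge, matching bounds for $d\ge3$ were available only for specific models, notably the Fredrickson--Andersen models~\cite{CMRT,MT,HMT2} and the East model~\cite{CFM}. This leaves the following question.

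\begin{question*}
What are the universality classes of KCM on $\Z^d$ when $d\ge3$?
\end{question*}

We answer it as follows (see Theorems~\ref{thm:super} and~\ref{thm:crit}). Let $T$ denote either $\trel$ or $\Et$. For subcritical families $T=\infty$ when $q$ is small, so two cases remain.

\medskip
\noindent\textbf{Supercritical KCM.} \emph{If $r=1$, then $T=q^{-\Theta(1)}$ when the stable directions of $\cU$ lie in a hyperplane, and $T=\exp(\Theta(\log^2q))$ when they do not.}

\medskip
\noindent\textbf{Critical KCM.} \emph{If $2\le r\le d$, then $T=\exp_{(r-1)}(q^{-\Theta(1)})$.}
\medskip

The lower bounds come from~\cite{BBMSlower} and from a theorem of Mar\^ech\'e~\cite{Mar}; the upper bounds for $d\ge3$ are new. In the critical case they follow from a quantitative result, Theorem~\ref{thm:main}: the logarithm of $\trel$ is at most a power, depending only on $d$, of the length scale on which infected half-spaces advance. We do not determine the exponent hidden in $q^{-\Theta(1)}$. It is unknown for general $\cU$ even in bootstrap percolation, and for $d=2$ the results cited above are more precise than ours.

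The proof of the upper bounds uses no earlier result on bootstrap percolation, and in particular it does not rely on the long construction in~\cite{BBMSupper}. Its main ingredient is a new choice of droplet, which reduces the geometry to a page. Section~\ref{sec:roadmap} describes the argument and the earlier ideas on which it draws.

\subsection{Notation}
We write $Q_m=[-m,m]^d\cap\Z^d$, and $\rho$ for a positive integer such that every rule lies in $Q_\rho$. A \emph{direction} is a non-zero vector $u\in\R^d$, and
\[
\bbH_u=\{x\in\Z^d:\ip xu<0\}.
\]
We always assume that $q\le1/2$. The set $A\subset\Z^d$ contains each site independently with probability $q$, and we identify it with the set of empty sites of a configuration $\omega$. If $G$ is an event, then $G+x$ is its translate by $x$. The letters $C$ and $c$ denote positive constants that may change from line to line. They, and the constants implicit in $O(\cdot)$ and $\Theta(\cdot)$, may depend on $\cU$ and on directions fixed in advance, but not on $q$.

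\section{Universality classes for KCM and main results}

\subsection{Bootstrap percolation and the resistance}

Given $B\subset\Z^d$, set $B_0=B$ and
\[
B_{k+1}=B_k\cup\{x\in\Z^d: x+X\subset B_k\text{ for some }X\in\cU\}.
\]
For $\Gamma\subset\Z^d$, we write $[B]^\Gamma$ for the set of eventually infected sites when the process starts from $B\cap\Gamma$ and only sites of $\Gamma$ can be infected. A direction $u$ is \emph{unstable} if some rule is contained in $\bbH_u$, and \emph{stable} otherwise.

Growth on the boundary of an infected half-space is described by the \emph{induced family}
\[
\cU[u]=\big\{X\cap u^\perp: X\in\cU,\ \ip xu\le0\text{ for all }x\in X\big\}.
\]
This may have no rules, and it contains the empty rule exactly when $u$ is unstable. We use the word \emph{family}, as opposed to \emph{update family}, when these two possibilities are allowed.

\begin{definition}\label{def:r}
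Let $\cU$ be a family whose rules lie in a subspace $E\subset\R^d$. If $\emptyset\in\cU$, set $r_E(\cU)=0$. Otherwise set $r_E(\cU)=1$ if $E=\{0\}$, and
\[
r_E(\cU)=1+\min_{w\in E\setminus\{0\}}\ \max_{u\in E:\ \ip uw>0}\ r_{E\cap u^\perp}\big(\cU[u]\big)
\]
if $E\ne\{0\}$. The \emph{resistance} of an update family is $r=r(\cU)=r_{\R^d}(\cU)$. It is \emph{supercritical} if $r=1$, \emph{critical} if $2\le r\le d$, and \emph{subcritical} if $r=d+1$.
\end{definition}

This is the definition of~\cite[Section~2]{BBMSupper}, where the recursion is phrased in terms of the stable directions on a small sphere around $u$. Indeed, if $v\perp u$ is a unit vector and $\eta>0$ is small, then $u+\eta v$ is stable for $\cU$ if and only if $v$ is stable for $\cU[u]$. Note that $\cU$ is supercritical if and only if some open hemisphere consists of unstable directions.

Let $p_c(\Z_n^d,\cU)$ be the infimum of those $p$ for which a $p$-random subset of the torus $\Z_n^d$ infects the whole torus with probability at least $1/2$. We will use the following theorem for our lower bound.

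\begin{theorem}[{\cite[Theorem 3.1]{BBMSlower}}]\label{thm:BBMS}
If $\cU$ is critical with resistance $r$, then
\[
p_c(\Z_n^d,\cU)\ge\big(\log_{(r-1)}n\big)^{-(d-1)-o(1)}\qquad\text{as }n\to\infty,
\]
where $\log_{(k)}$ is the $k$-fold iterated logarithm.
\end{theorem}

If $\cU$ is subcritical and $q$ is small, then with positive probability the origin is never infected~\cite{BBMSsub,HS}. For upper bounds we need two length scales.

\begin{definition}\label{def:lengths}
The \emph{decay length} $\lambda(\cU)$ is the least integer $\lambda\ge1$ such that
\[
\bbP\big(0\notin[A]^{Q_m}\big)\le e^{-m/\lambda}\qquad\text{for all integers }m\ge\lambda,
\]
or $\infty$ if there is none. The \emph{crossing length} $\ell(u)$ of a direction $u$ is defined in the same way, with $A\cup\bbH_u$ in place of $A$. For a direction $w$ we set
\[
\ell_w=\sup\{\ell(u):\ip uw>0\}.
\]
\end{definition}

\subsection{General finite range KCM}

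Let $\mu$ be the product measure on $\{0,1\}^{\Z^d}$ under which each site is empty (in state $0$) with probability $q$. We write $\mu_B$ for averaging over the sites of $B$, and $\mu_x$ and $\var_x$ for the mean and variance with respect to $\omega_x$. Let $c_x$ be the indicator that $x+X$ is empty for some $X\in\cU$. A flip at $x$ is \emph{legal} if $c_x=1$. The KCM has generator and Dirichlet form
\[
\mathcal Lf=\sum_xc_x\,(\mu_xf-f),\qquad \cD(f)=\sum_x\mu\big(c_x\var_x(f)\big).
\]
The relaxation time $\trel$ is the least constant such that $\var(f)\le\trel\,\cD(f)$ for every local function $f$. It controls the mean infection time through
\begin{equation}\label{eq:tau}
\Et\le\trel/q;
\end{equation}
see~\cite[Theorem 4.7]{CMRT2} or~\cite[Section 2.2]{MMT}. In the other direction we have the following variant of~\cite[Lemma 4.3]{MT}, which is proved in the Appendix.

\begin{lemma}\label{lem:speed}
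For every $k\ge1$ we have $\bbP(0\notin A_k)\le C\,\Et/k$.
\end{lemma}

\subsection{Universality results}

Following~\cite{Mor,Mar}, we call a supercritical family \emph{unrooted} if its stable directions lie in a linear hyperplane, and \emph{rooted} otherwise. In the next two theorems $d\ge1$ is arbitrary, and $T$ denotes either $\trel$ or $\Et$.

\begin{maintheorem}[Supercritical KCM]\label{thm:super}
Let $\cU$ be a supercritical update family on $\Z^d$. As $q\to0$,
\begin{enumerate}
\item[(a)] if $\cU$ is unrooted, then $T=q^{-\Theta(1)}$;
\item[(b)] if $\cU$ is rooted, then $T=\exp\big(\Theta\big(\log^2(1/q)\big)\big)$.
\end{enumerate}
\end{maintheorem}

\begin{maintheorem}[Critical KCM]\label{thm:crit}
Let $\cU$ be a critical update family on $\Z^d$ with resistance $r$. As $q\to0$,
\[
T=\exp_{(r-1)}\big(q^{-\Theta(1)}\big).
\]
\end{maintheorem}

The upper bound in Theorem~\ref{thm:crit} is obtained by iterating the following result, which does not require $q$ to be small.

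\begin{maintheorem}\label{thm:main}
For each $d\ge2$ there exists $\gamma=\gamma(d)$ with the following property. Let $\cU$ be an update family on $\Z^d$, let $w\in\Z^d\setminus\{0\}$, and suppose that some direction $u$ with $\ip uw>0$ is unstable. Then there exists $C=C(\cU,w)$ such that, for all $0<q\le1/2$,
\[
\max\{\trel,\lambda(\cU)\}\le\exp\Big(C\big(\ell_w+\log(1/q)\big)^{\gamma}\Big).
\]
\end{maintheorem}

The power $\gamma$ cannot be dispensed with. For the Duarte model, with $w$ its direction of growth, we have $\ell_w=\Theta(1/q)$, whereas $\log\Et=\Theta(q^{-2}\log^4(1/q))$ by~\cite{MMT,MaMaT}.

It is natural to ask for the exponent in Theorem~\ref{thm:crit}. An explicit answer is unlikely, because the corresponding exponent for bootstrap percolation is uncomputable in general when $r<d$ (see~\cite[Section 1]{BBMSlower}). One can still hope to compare the two processes. Let $T_\cU$ be the median of the first time $k$ at which $0\in A_k$.

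\begin{conjecture}\label{conj}
For every critical update family on $\Z^d$, we have $\log\Et=O\big((\log T_\cU)^2\big)$.
\end{conjecture}

For $d=2$ this follows from~\cite{BDMS,Har}. In general it would imply that the two exponents agree when $r\ge3$, and differ by a factor of at most two when $r=2$. We have not been able to prove it.

\subsection{Heuristics and roadmap}\label{sec:roadmap}

The mechanism behind our upper bounds is the one identified in~\cite{MT,MMT}. A rare, completely empty droplet travels through a typical environment to the place where it is needed, and heals its trail as in the East model. We need three things to make this work in general.

The first is a way to turn a strategy for infecting the origin into a Poincar\'e inequality. We measure a strategy by the number of infected sites that it has to remember at any one time, or in other words by its number of \emph{pebbles}. Bennett's simulation of irreversible computations~\cite{Ben}, which is the same halving scheme as the optimal strategy for the East model~\cite{CDG}, makes any strategy reversible at a modest cost. The long-range Poincar\'e inequality of~\cite{MT} and canonical paths then bound $\trel$ (Section~\ref{sec:poincare}). From that point on, all of our arguments are monotone.

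The second is a droplet that can move. The trouble lies at edges and corners, and was overcome in~\cite{BSU,BBMSupper} by adding faces in so-called quasi-stable directions. We take this idea to an extreme, and use the zonotope generated by \emph{all} vectors of $Q_a$, where $a$ is large compared with $\ell_w$. When this polytope is pushed in direction $w$, every new site sees within distance $a$ a complete half-space of earlier sites (Section~\ref{sec:zono}). Edges and corners then need no separate treatment. With $a$ constant, this already handles supercritical families (Section~\ref{sec:super}).

The third is a way to make the droplet travel far enough. It typically gets stuck after about $e^{a/\ell_w}$ steps, which is much less than the distance from the origin to the nearest droplet. It must therefore widen as it goes. Widening means infecting the sides of the tube that it has swept out, which is a problem of the same kind in a lower dimension. We solve it by induction, in the spirit of~\cite{Sch,BBMSupper}, and check that each dimension raises the number of pebbles only to a fixed power. This proves Theorem~\ref{thm:main} (Section~\ref{sec:core}), and an induction on the resistance gives Theorem~\ref{thm:crit} (Section~\ref{sec:crit}).

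\section{Constrained Poincar\'e inequalities}\label{sec:poincare}

\subsection{Pebbling}

Let $B\subset\Z^d$. A site $y$ is \emph{available} for a set $W$ if $y\in B$, or if $y+X\subset W$ for some $X\in\cU$.

\begin{definition}\label{def:pebbling}
Let $\Gamma\subset\Z^d$ be finite. A \emph{pebbling} from $B$ in $\Gamma$ with $m$ pebbles is a sequence $\emptyset=W_0,W_1,\dots,W_k$ of subsets of $\Gamma$ of size at most $m$ such that, for each $i$, either $W_{i+1}\subset W_i$, or $W_{i+1}=W_i\cup\{y\}$ with $y$ available for $W_i$. It is \emph{reversible} if, whenever $W_i\neq W_{i+1}$, these sets differ in a single site, and this site is available for the smaller of the two.

We write $[B]^\Gamma_m$ for the set of sites that appear in some such pebbling, and $\rev B^\Gamma_m$ for the set of those that appear in a reversible one.
\end{definition}

These sets depend only on $B\cap\Gamma$, and increase with $B$, $\Gamma$ and $m$. Clearly $[B]^\Gamma_m\subset[B]^\Gamma$, with equality if $m\ge|\Gamma|$. A sequence of moves remains valid if a fixed set is added to all of its terms; we call this running the sequence \emph{on top of} that set. It follows that
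\begin{equation}\label{eq:compose}
\Gamma'\subset\Gamma\ \text{ and }\ B'\cap\Gamma'\subset[B]^\Gamma_m\qquad\Longrightarrow\qquad[B']^{\Gamma'}_{m'}\subset[B]^\Gamma_{m+m'}.
\end{equation}
Indeed, whenever a pebbling from $B'$ adds a site $y\in B'$, we can run a pebbling of $y$ from $B$ on top of the current set, and then discard the auxiliary pebbles.

\begin{lemma}[Bennett~\cite{Ben}]\label{lem:bennett}
If $M\ge m\big(2+m\log_2(|\Gamma|+1)\big)$, then $[B]^\Gamma_m\subset\rev B^\Gamma_M$.
\end{lemma}

\begin{proof}
Let $W_0,\dots,W_k$ be a shortest pebbling that reaches a given site. Its terms are distinct, so $k\le(|\Gamma|+1)^m$. It suffices to show that if $0\le j-i\le2^t$, then one can pass from $W_i$ to $W_i\cup W_j$ by reversible moves, using at most $(t+1)m$ pebbles.

This is clear for $t=0$. For the induction step let $l=\lfloor(i+j)/2\rfloor$. Pass from $W_i$ to $W_i\cup W_l$. Next pass from $W_l$ to $W_l\cup W_j$, on top of $W_i$. Finally run the first sequence backwards, on top of $W_j$. This ends at $W_i\cup W_j$ and needs at most $m$ extra pebbles.
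\end{proof}

\subsection{From pebbling to the relaxation time}

The following is the only place in the proof of the upper bounds where the KCM itself appears.

\begin{theorem}\label{thm:poincare}
Let $u$ be an unstable direction of an update family $\cU$. There exists $C=C(\cU,u)$ such that the following holds. Let $h,M\ge1$, and let $\Gamma\ni0$ be a finite set with $\ip xu\le h$ for all $x\in\Gamma$. If
\[
\bbP\big(0\notin\rev A^\Gamma_M\big)\le\frac1{Ch^{2d}|\Gamma|},
\qquad\text{then}\qquad
\trel\le\Big(\frac{Ch|\Gamma|}q\Big)^{Ch^dM}.
\]
\end{theorem}

We start from a special case of an inequality of Martinelli and Toninelli~\cite[Section~2]{MT}. A short proof is included in the Appendix.

\begin{lemma}\label{lem:MT}
Let $\Delta\subset\bbH_u$ be finite, and let $G$ be an event determined by $A\cap\Delta$ such that $(|\Delta|+1)\,\mu(G^c)\le1/4$. Then every local function $f$ satisfies
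\[
\var(f)\le4\sum_x\mu\big(\id_{G+x}\var_x(f)\big).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:poincare}]
Fix a rule $X\subset\bbH_u$, and let $S_i=X+\dots+X$ be its $i$-fold sumset. Choose $k=O(h)$ so that $\ip yu<-h$ for all $y\in S_k$. Set
\[
S=S_1\cup\dots\cup S_k,\qquad\Delta=S\cup(S_k+\Gamma),\qquad G=\big\{y\in\rev A^{y+\Gamma}_M\text{ for all }y\in S_k\big\}.
\]
Then $\Delta\subset\bbH_u$, $|S|=O(h^d)$ and $|\Delta|=O(h^d|\Gamma|)$. By the union bound, Lemma~\ref{lem:MT} applies to $G$ if $C$ is large enough.

For a set $P$, let $\omega^P$ be obtained from $\omega$ by emptying $P$. Let $\cP$ be the collection of subsets of $\Delta\cup\{0\}$ of size at most $M'=|S|(M+1)+1$. Suppose that $\omega\in G$ and $\omega_0=1$. Run the reversible pebblings of the sites of $S_k$ one after another, each on top of what the previous ones have left, and then add the sites of $S_{k-1},\dots,S_1$ in this order. This gives a reversible pebbling $P_0,\dots,P_l$ from $A$ in $\Delta$ with $X\subset P_l$. As $P$ runs through
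\[
P_0,\ \dots,\ P_l,\ P_l\cup\{0\},\ \dots,\ P_0\cup\{0\},
\]
the configuration $\omega^P$ passes from $\omega$ to $\omega^{\{0\}}$. Each step is either trivial or a legal flip in $\Delta\cup\{0\}$. All of these sets belong to $\cP$, and after erasing loops each occurs at most once.

Let $\nabla_yf$ be the difference between the values of $f$ with $y$ empty and with $y$ occupied, so that $\var_y(f)=q(1-q)(\nabla_yf)^2$. Define $g\ge0$ by
\[
g^2=\sum_{y\in\Delta\cup\{0\}}c_y\,(\nabla_yf)^2.
\]
The path above shows that $|\nabla_0f(\omega)|\le\sum_{P\in\cP}g(\omega^P)$. The $\mu$-average of $g(\omega^P)^2$ is at most $q^{-|P|}\mu(g^2)$, and neither $G$ nor $\nabla_0f$ depends on $\omega_0$. Hence, by Cauchy--Schwarz,
\[
\mu\big(\id_G(\nabla_0f)^2\big)\le2|\cP|^2q^{-M'}\mu(g^2).
\]
Multiplying by $q(1-q)$, summing over translations and using Lemma~\ref{lem:MT}, we obtain
\[
\var(f)\le8(|\Delta|+1)\,|\cP|^2q^{-M'}\,\cD(f).
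\]
Since $|\cP|\le(|\Delta|+2)^{M'}$ and $M'=O(h^dM)$, the theorem follows.
\end{proof}

\section{Zonotopes and spreading of infection}\label{sec:zono}

For an integer $a\ge1$, define the polytope $Z_a$ and the \emph{droplet} $K_a$ by
\[
Z_a=\Big\{\sum_{x\in Q_a}\theta_xx:\ -1\le\theta_x\le1\Big\},\qquad K_a=Z_a\cap\Z^d.
\]
Then $[-1,1]^d\subset Z_a$, and for $a\ge3^d$ we have
\begin{equation}\label{eq:size}
Z_a\subset[-a^{d+2},a^{d+2}]^d,\qquad|Q_a|\le|K_a|\le V(a):=(3a^{d+2})^d.
\end{equation}
Every point $p$ of a polytope lies in the relative interior of a unique face, where the polytope itself counts as a face. We call the dimension of this face the \emph{rank} of $p$.

\begin{lemma}\label{lem:face}
Let $s\ge1$, and let $p$ be a boundary point of $Z=sZ_a$. There is a direction $v$ such that $p$ maximises $\ip\cdot v$ on $Z$ and the following hold for all $x\in Q_a$.
\begin{enumerate}
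\item[(i)] If $\ip xv<0$, then $p+x\in Z$, and $p+x$ has larger rank than $p$.
\item[(ii)] If $\ip xv\le0$, then $p+\varepsilon x\in Z$ for all small $\varepsilon>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $F$ be the face with $p$ in its relative interior, and choose $v$ so that $F$ is the set of maximisers of $\ip\cdot v$ on $Z$. Write $p=\sum\theta_zz$ with $|\theta_z|\le s$. If $\ip xv<0$, then maximality forces $\theta_x=-s$, so the segment from $p$ to $p+2x$ lies in $Z$. The smallest face containing its midpoint $p+x$ therefore contains $p$, and hence $F$. It is larger than $F$, since $p+x\notin F$. This proves~(i), and also~(ii) when $\ip xv<0$.

Finally, $F$ is a translate of the sum of the segments $[-s,s]z$ over $z\in Q_a\cap v^\perp$. So if $\ip xv=0$, then $x$ is parallel to $F$, and $p+\varepsilon x\in F$ for small $\varepsilon$.
\end{proof}

We can now both translate and dilate a droplet, one site at a time.

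\begin{proposition}\label{prop:spread}
Let $D$ be one of the following sets:
\begin{enumerate}
\item[(A)] $D=(K_a+w)\setminus K_a$, where $w\in Q_a\setminus\{0\}$;
\item[(B)] $D=(\sigma Z_a\cap\Z^d)\setminus K_a$, where $\sigma\ge1$.
\end{enumerate}
Then the sites of $D$ can be listed as $y_1,y_2,\dots$, and directions $v_1,v_2,\dots$ can be chosen, so that
\begin{equation}\label{eq:spread}
y_i+(\bbH_{v_i}\cap Q_a)\subset K_a\cup\{y_1,\dots,y_{i-1}\}
\end{equation}
for every $i$. Moreover, $\ip{v_i}w>0$ in case \textup{(A)}, and $\ip{v_i}{y_i}>0$ in case \textup{(B)}.
\end{proposition}

\begin{proof}
(A) For $y\in D$, let $s(y)\in(0,1]$ be the least $s\ge0$ with $y\in Z_a+sw$. List $D$ by increasing $s(y)$, and break ties by decreasing rank of $y$ in $Z_a+s(y)w$.

Fix $y\in D$, and set $s=s(y)$ and $p=y-sw$. Then $p\in Z_a$, but $p+\varepsilon w\notin Z_a$ for small $\varepsilon>0$. So $p$ is a boundary point, and the direction $v$ given by Lemma~\ref{lem:face} satisfies $\ip vw>0$, by~(ii). Let $x\in\bbH_v\cap Q_a$. By~(i), the site $y+x$ lies in $Z_a+sw$, where it has larger rank than $y$. Since $Z_a$ is a union of translates of the segment $[-1,1]w$, we have $Z_a+sw\subset Z_a\cup(Z_a+w)$. Hence either $y+x\in K_a$, or $y+x$ belongs to $D$ and precedes $y$.

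(B) Let $s(y)\in(1,\sigma]$ be the least $s$ with $y\in sZ_a$. List $D$ by increasing $s(y)$, and break ties by decreasing rank in $s(y)Z_a$. Apply Lemma~\ref{lem:face} to the boundary point $y$ of $s(y)Z_a$. Part~(i) gives~\eqref{eq:spread}, and $\ip vy>0$ because the origin is an interior point.
\end{proof}

We will need to move droplets in a lattice direction. Given a family $\cU$, call two directions $u$ and $u'$ \emph{equivalent} if $\ip xu$ and $\ip x{u'}$ have the same sign (positive, negative or zero) for every site $x$ of every rule. There are finitely many classes, and $\cU[u]$ depends only on the class of $u$.

\begin{lemma}\label{lem:rational}
Let $\cB$ be a union of equivalence classes. If some $w\ne0$ satisfies $\ip uw\le0$ for all $u\in\cB$, then so does some $w\in\Z^d\setminus\{0\}$.
\end{lemma}

\begin{proof}
The closure of each class is a rational polyhedral cone, so it is generated by finitely many integer vectors. The admissible vectors $w$ therefore form a rational polyhedral cone. Since this cone is not $\{0\}$, it contains a non-zero integer point.
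\end{proof}

\section{Supercritical KCM: proof of Theorem~\ref{thm:super}}\label{sec:super}

\subsection{The upper bounds}

By Lemma~\ref{lem:rational}, applied to the set of stable directions, there exists $w\in\Z^d\setminus\{0\}$ such that every $u$ with $\ip uw>0$ is unstable. If $\cU$ is unrooted, we apply the lemma to the stable directions together with their opposites, and obtain a $w$ such that $-w$ has this property too. Fix $a\ge\rho$ with $w\in Q_a$, and set $K=K_a$.

In Proposition~\ref{prop:spread}(A) each $v_i$ is unstable, so $\bbH_{v_i}\cap Q_a$ contains a rule. We can therefore pass from $K$ to $K\cup(K+w)$ by adding available sites one at a time, and then discard the sites outside $K+w$. If $\cU$ is unrooted, then we can also pass from $K+w$ to $K\cup(K+w)$ by adding available sites. In that case the discarding can be done by reversible moves.

For an integer $L\ge1$, let $\Gamma_L=\bigcup_{s=0}^L(K-sw)$. If one of these translates of $K$ is contained in $A$, then we can pebble it and move it to the origin. At least $cL$ of them are pairwise disjoint, so
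\begin{equation}\label{eq:tube1}
\bbP\big(0\notin[A]^{\Gamma_L}_{2|K|}\big)\le\exp\big(-cLq^{|K|}\big).
\end{equation}
If $\cU$ is unrooted, the same bound holds for $\rev A^{\Gamma_L}_{2|K|}$.

Now take $L=\lceil q^{-|K|-1}\rceil$. We apply Theorem~\ref{thm:poincare} with $u=w$, $\Gamma=\Gamma_L$ and $h=O(1)$; its hypothesis holds for small $q$ because $|\Gamma_L|=q^{-O(1)}$. In the unrooted case we take $M=2|K|$ and obtain $\trel\le q^{-O(1)}$. In the rooted case Lemma~\ref{lem:bennett} allows us to take $M=O(\log(1/q))$, and we obtain $\trel\le\exp(O(\log^2(1/q)))$. The bounds on $\Et$ follow from~\eqref{eq:tau}.

For later use, note that $\Gamma_L\subset Q_{CL}$. Hence~\eqref{eq:tube1} also gives
\begin{equation}\label{eq:lambda1}
\lambda(\cU)\le q^{-O(1)}\qquad\text{for every supercritical }\cU.
\end{equation}

\subsection{The lower bounds}

The test function $f=\omega_0$ shows that $\trel\ge1/\mu(c_0)\ge c/q$. Also $\bbP(0\in A_k)\le|Q_{\rho k}|\,q$, so Lemma~\ref{lem:speed} gives
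\begin{equation}\label{eq:poly}
\Et\ge cq^{-1/d}
\end{equation}
for every update family. This completes the proof of~(a).

For~(b) we repeat in $d$ dimensions the bottleneck argument of~\cite{MaMaT}. Its input is the following theorem.

\begin{theorem}[Mar\^ech\'e~\cite{Mar}]\label{thm:mareche}
Suppose that the stable directions of $\cU$ do not lie in a hyperplane. There exists $\kappa>0$ such that the following holds for every $n$, with $\Lambda=Q_{\lfloor\kappa n2^n\rfloor}$. If $\Lambda$ is initially fully occupied, then no sequence of legal flips empties the origin while keeping at most $n$ empty sites in $\Lambda$, even if all sites outside $\Lambda$ are treated as empty.
\end{theorem}

Take $n=\lfloor\varepsilon\log(1/q)\rfloor$, with $\varepsilon>0$ so small that $|\Lambda|\le q^{-1/2}$ for small $q$. With probability at least $1-q^{1/2}$, the box $\Lambda$ is initially fully occupied. If so, and if $\tau_0\le t$, then $\Lambda$ contains more than $n$ empty sites just after some clock in $\Lambda$ rings before time $t$. By stationarity, the expected number of such rings is at most
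\[
t\,|\Lambda|\,(|\Lambda|q)^{n+1}\le tq^{n/2}.
\]
Taking $t=q^{-n/4}$, we obtain $\Et\ge\exp(c\log^2(1/q))$. By~\eqref{eq:tau}, the same holds for $\trel$. \qed

\section{Widening a droplet: proof of Theorem~\ref{thm:main}}\label{sec:core}

We may assume that $\ell_w<\infty$ and that $w$ is primitive. An element of $GL_d(\Z)$ maps $w$ to $e_d$. This change of coordinates does not affect $\trel$, and it changes $\ell_w$ and $\lambda(\cU)$ by at most a constant factor, since the image of a cube lies between two cubes of comparable size. So from now on $w=e_d$. We write sites as $(y,s)\in\Z^{d-1}\times\Z$, and call $s$ the \emph{height}.

Set $n=\lceil C_0(\ell_w+\log(1/q))\rceil$, where $C_0=C_0(\cU)$ is a large constant. Thus $n$ is as large as we wish, $q\ge e^{-n}$, and
\begin{equation}\label{eq:hyp}
\bbP\big(0\notin[A\cup\bbH_u]^{Q_a}\big)\le e^{-a/n}\qquad\text{whenever }a\ge n\text{ and }\ip uw>0.
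\end{equation}

\subsection{Wedges and tubes}

The next definition describes what is already infected when we work on a side of a tube, on a side of a side, and so on.

\begin{definition}
The pair $(\emptyset,\R^d)$ is a \emph{wedge}. If $(H,E)$ is a wedge, and $v$ is a direction that is orthogonal to $w$ but not to $E$, then $\big(H\cup(E\cap\bbH_v),\,E\cap v^\perp\big)$ is a wedge. The \emph{dimension} of $(H,E)$ is that of the subspace $E$.
\end{definition}

Suppose that $(H,E)$ is constructed using the directions $p_1,\dots,p_k$. Then $E$ is their orthogonal complement, so $w\in E$. The set $H$ consists of those sites $x\notin E$ for which the first non-zero term of $\ip x{p_1},\dots,\ip x{p_k}$ is negative. Consequently:
\begin{enumerate}
\item[(W1)] $H+z=H$ for every site $z\in E$.
\item[(W2)] If $\ip vw>0$ and $a\ge1$, then there exists $u$ with $\ip uw>0$ and
\[
\bbH_u\cap Q_a=\big(H\cup(E\cap\bbH_v)\big)\cap Q_a.
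\]
\end{enumerate}
For (W2), take $u=p_1+\varepsilon p_2+\dots+\varepsilon^{k-1}p_k+\varepsilon^kv$ with $\varepsilon>0$ small.

\begin{lemma}\label{lem:tube}
Let $(H,E)$ be a wedge, let $a\ge n$ be an integer, and set $K=K_a\cap E$. There is an increasing event $\cT_a$, determined by $A\cap(K+w+Q_a)$ and satisfying
\[
\bbP(\cT_a^c)\le V(a)e^{-a/n},
\]
with the following property. Let $s_0\le s_1$ be integers, and suppose that $\cT_a+sw$ holds for all $s_0\le s<s_1$. Then, for all $s_0\le s\le s_1$,
\[
K+sw\subset\big[A\cup H\cup(K+s_0w)\big]^\Gamma_{3V(a)},\qquad\text{where }\Gamma=\bigcup_{s'=s_0}^{s_1}(K+s'w+Q_a).
\]
\end{lemma}

\begin{proof}
Take the list from Proposition~\ref{prop:spread}(A), keep only the sites in $E$, and renumber. This lists $(K+w)\setminus K$ as $y_1,y_2,\dots$, with directions $v_1,v_2,\dots$. Let $u_i$ be obtained from $v_i$ by (W2). By~\eqref{eq:spread} and (W1),
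\[
y_i+(\bbH_{u_i}\cap Q_a)\subset H\cup K\cup\{y_1,\dots,y_{i-1}\}.
\]
Let $\cT_a$ be the event that $y_i\in[A\cup(y_i+\bbH_{u_i})]^{y_i+Q_a}$ for every $i$. The bound on its probability follows from~\eqref{eq:size} and~\eqref{eq:hyp}.

Suppose that $\cT_a$ holds and that $K\cup\{y_1,\dots,y_{i-1}\}$ is pebbled. Since the sites of $A\cup H$ are always available, we can pebble $y_i$ using at most $|Q_a|$ further pebbles, all in $y_i+Q_a$, and then discard the auxiliary ones. In this way we pass from $K$ to $K+w$ with at most $2|K|+|Q_a|\le3V(a)$ pebbles. By (W1), the same step can be repeated at every height.
\end{proof}

\subsection{The core of the proof}

Set $m_0=t_0=n$. For $1\le j\le d$, define
\begin{equation}\label{eq:scales}
\begin{gathered}
a_j=m_{j-1}^3,\qquad t_j=V(a_j)^2,\qquad b_j=V(a_j)^4,\\
R_j=b_j^{2d+4},\qquad N_j=(3R_j)^d,\qquad m_j=N_j^2.
\end{gathered}
\end{equation}
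Then $n\le t_j\le m_j$. All of these numbers are bounded by a power of $n$ that depends only on $d$, so we may assume that they are at most $2^{n/10}$. Define the long thin boxes
\[
\Gamma_j=\big([-m_j,m_j]^{d-1}\times[-2^{t_j},m_j]\big)\cap\Z^d.
\]

\begin{proposition}\label{prop:core}
For every $1\le j\le d$ and every wedge $(H,E)$ of dimension $j$,
\[
\bbP\big(0\notin[A\cup H]^{\Gamma_j}_{m_j}\big)\le2^{-2dt_j}.
\]
\end{proposition}

\begin{proof}
We use induction on $j$; when $j=1$ the induction hypothesis will not be called upon. Write $m=m_{j-1}$ and $T=2^{t_{j-1}}$, and drop the index $j$ from $a,b,R,N$. Set
\[
V=V(a),\qquad S=4NT,\qquad K=K_a\cap E,\qquad K^+=K_b\cap E.
\]
Note that $2^n\le T\le2^m$, and that $m$, $V$, $V(b)\le N\le T^{1/10}$. We will find a translate of the small droplet $K$ in $A$, move it for $S$ steps, widen the resulting tube until it contains a translate of $K^+$, and move that to the origin.

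\medskip
\noindent\emph{Step 1: the order of widening.}
Write $E=E'\times\R$, and let $Y\subset\R^{d-1}$ be the $(d-1)$-dimensional version of $Z_m$. Since $m\le a$, we have $Y\times\{0\}\subset Z_a$. Moreover,
\[
[-b^{d+2},b^{d+2}]^{d-1}\subset b^{d+2}\,Y\subset[-R,R]^{d-1}.
\]
Apply Proposition~\ref{prop:spread}(B) in dimension $d-1$, with $\sigma=b^{d+2}$, and keep only the sites in $E'$. We obtain a list $y_1,\dots,y_J$ of the lattice points of $(b^{d+2}Y\setminus Y)\cap E'$, where $J\le N$, and directions $v_1,\dots,v_J\in\R^{d-1}$. If $j=1$, then $E'=\{0\}$ and $J=0$.

Since $\ip{v_i}{y_i}>0$, the direction $(v_i,0)$ is orthogonal to $w$ but not to $E$. Therefore
\[
H_i=H\cup\big(E\cap\bbH_{(v_i,0)}\big)
\]
is the first component of a wedge of dimension $j-1$.

\medskip
\noindent\emph{Step 2: creating a large droplet.}
Let $\cA$ be the event that the following all hold:
\begin{enumerate}
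\item[(a)] $K\subset A$;
\item[(b)] $\cT_a+sw$ holds for all $0\le s<S$;
\item[(c)] $z\in[A\cup(z+H_i)]^{z+\Gamma_{j-1}}_m$ for all $z=(y_i,s)$ with $1\le i\le J$ and $iT\le s\le S-iT$.
\end{enumerate}
All of the regions involved lie in
\[
\Lambda=\big([-2R,2R]^{d-1}\times[-S,2S]\big)\cap\Z^d,
\]
so $\cA$ is determined by $A\cap\Lambda$. By Lemma~\ref{lem:tube}, condition (b) fails with probability at most
\[
SVe^{-a/n}\le T^2e^{-m^2}\le4^me^{-m^2}\le1/4.
\]
If $J\ge1$, then by the induction hypothesis (c) fails with probability at most $NS\,T^{-2d}\le1/4$. All three conditions are increasing in $A$, so Harris's inequality gives
\begin{equation}\label{eq:seed}
\bbP(\cA)\ge q^{V}/2\ge e^{-nV}/2.
\end{equation}

\begin{claim}\label{claim}
If $\cA$ holds, then $K^++(S/2)w\subset[A\cup H]^\Lambda_{3V+Nm}$.
\end{claim}

\begin{proof}[Proof of the claim]
For $0\le i\le J$, let $D_i$ be the set of sites $(y,s)$ such that
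\[
y\in(Y\cap E')\cup\{y_1,\dots,y_i\}\qquad\text{and}\qquad iT\le s\le S-iT.
\]
We show by induction on $i$ that $D_i\subset[A\cup H]^\Lambda_{3V+im}$. Every site of $D_0$ lies in $K+sw$ for some $0\le s\le S$, so the case $i=0$ follows from (a), (b) and Lemma~\ref{lem:tube}.

Now let $i\ge1$. A site of $D_i\setminus D_{i-1}$ has the form $z=(y_i,s)$ with $iT\le s\le S-iT$. The sites of $\Gamma_{j-1}$ have height between $-T$ and $T$, and their other coordinates are at most $m$ in absolute value. Hence, by (W1) and~\eqref{eq:spread},
\[
(z+H_i)\cap(z+\Gamma_{j-1})\subset H\cup D_{i-1}.
\]
By (c) and~\eqref{eq:compose}, it follows that $z\in[A\cup H]^\Lambda_{3V+(i-1)m+m}$. This completes the induction.

Finally, $K^+\subset E\cap[-b^{d+2},b^{d+2}]^d$ by~\eqref{eq:size}, and $S/2=2NT$. Thus $K^++(S/2)w\subset D_J$.
\end{proof}

\noindent\emph{Step 3: reaching the origin.}
Let $I=\lfloor2^{t_j}/(5S)\rfloor$. The boxes $\Lambda-4kSw$, for $1\le k\le I$, are pairwise disjoint and contained in $\Gamma_j$. The events $\cA-4kSw$ are therefore independent. Recall that $t_j=V^2$, that $S\le4^m$, and that $V\ge m^3\ge n^3$. By~\eqref{eq:seed} we have $I\,\bbP(\cA)\ge2^{V^2/2}$, so the probability that none of these events holds is at most
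\[
\exp\big(-2^{V^2/2}\big)\le\tfrac12\,2^{-2dt_j}.
\]
Next, $b/n\ge V^3$, and $V(b)$ is bounded by a power of $V$. By Lemma~\ref{lem:tube}, the probability that $\cT_b+sw$ fails for some $-2^{t_j}\le s<0$ is at most
\[
2^{V^2}\,V(b)\,e^{-V^3}\le\tfrac12\,2^{-2dt_j}.
\]

Suppose that neither of these two bad events occurs. Choose $k$ such that $\cA-4kSw$ holds, and set $s_0=-4kS+S/2$. By Claim~\ref{claim} and (W1),
\[
K^++s_0w\subset[A\cup H]^{\Gamma_j}_{3V+Nm}.
\]
Apply Lemma~\ref{lem:tube} to $K^+$, with this $s_0$ and with $s_1=0$. The region $\Gamma$ in that lemma is contained in $\Gamma_j$, and $0\in K^+$. By~\eqref{eq:compose}, the origin can therefore be pebbled from $A\cup H$ in $\Gamma_j$ with
\[
3V+Nm+3V(b)\le N^2=m_j
\]
pebbles, as required.
\end{proof}

\subsection{Conclusion}

Applying Proposition~\ref{prop:core} to the wedge $(\emptyset,\R^d)$, we obtain
\begin{equation}\label{eq:top}
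\bbP\big(0\notin[A]^{\Gamma_d}_{m_d}\big)\le2^{-2dt_d}.
\end{equation}
To bound the decay length we also need a standard finite-size argument.

\begin{lemma}\label{lem:finite}
Let $\cU$ be an update family with an unstable direction. There exists $C$ such that if $L\ge C$ and $\bbP(0\notin[A]^{Q_L})\le L^{-2d}$, then $\lambda(\cU)\le CL$.
\end{lemma}

\begin{proof}
Fix a rule $X$ contained in an open half-space $\bbH_u$. Choose $k=O(L)$ so that no sum of $k$ or more elements of $X$ lies in $Q_{2L}$. Let $m\ge CL$, and set $\nu=\lfloor(m-L)/(\rho k)\rfloor$.

If $y\in Q_m\setminus[A]^{Q_m}$, then $y+X\not\subset[A]^{Q_m}$. So if $0\notin[A]^{Q_m}$, there is a path $0=y_0,y_1,\dots,y_{\nu k}$ in $Q_{m-L}\setminus[A]^{Q_m}$ whose steps belong to $X$. Each of its sites satisfies $y_i\notin[A]^{y_i+Q_L}$. There are at most $(3\rho k)^{d\nu}$ choices for $y_k,y_{2k},\dots,y_{\nu k}$, and the corresponding translates of $Q_L$ are disjoint. Hence, if $C$ is large enough,
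\[
\bbP\big(0\notin[A]^{Q_m}\big)\le\big((3\rho k)^dL^{-2d}\big)^\nu\le e^{-\nu}\le e^{-m/(CL)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $u$ be an unstable direction with $\ip uw>0$. Since $u_d>0$, we have $\ip xu\le h$ on $\Gamma_d$ for some $h=O(m_d)$. Also $|\Gamma_d|\le(3m_d)^d\,2^{t_d}$. By Lemma~\ref{lem:bennett}, the bound~\eqref{eq:top} holds for $\rev A^{\Gamma_d}_M$ with $M=O(m_d^3)$.

Since $t_d\ge n$ and $m_d$ is polynomial in $n$, the hypothesis of Theorem~\ref{thm:poincare} is satisfied if $C_0$ is large enough. Hence
\[
\log\trel\le Ch^dM\log\big(Ch|\Gamma_d|/q\big)\le Cm_d^{d+4}.
\]
Moreover, $\Gamma_d\subset Q_L$ for $L=2^{t_d}$, so~\eqref{eq:top} and Lemma~\ref{lem:finite} give $\lambda(\cU)\le C2^{t_d}$. Both $t_d$ and $m_d$ are bounded by a power of $n$ that depends only on $d$, and the theorem follows.
\end{proof}

\section{Critical KCM: proof of Theorem~\ref{thm:crit}}\label{sec:crit}

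\subsection{The upper bound}

It is convenient to regard every induced family as a family on $\Z^d$. Let $\cC_0$ be the set of families that contain the empty rule. For $r\ge1$, let $\cC_r$ be the set of families $\cU$ for which there exists $w\ne0$ such that
\begin{equation}\label{eq:class}
\cU[u]\in\cC_{r-1}\qquad\text{whenever }\ip uw>0.
\end{equation}
By induction, $\cC_0\subset\cC_r$ for every $r$, and the family with no rules belongs to no $\cC_r$. Hence every member of $\cC_r\setminus\cC_0$ is an update family.

\begin{lemma}\label{lem:class}
If the rules of $\cU$ lie in a subspace $E$ and $r_E(\cU)\le r\le\dim E$, then $\cU\in\cC_r$. In particular, an update family of resistance $r\le d$ belongs to $\cC_r$.
\end{lemma}

\begin{proof}
We use induction on $r$. If $r_E(\cU)=0$, then $\cU\in\cC_0\subset\cC_r$. Otherwise, let $w\in E$ attain the minimum in Definition~\ref{def:r}. Given $u\in\R^d$ with $\ip uw>0$, let $u'$ be its orthogonal projection onto $E$. Then $\ip{u'}w>0$ and $\cU[u]=\cU[u']$. Writing $F$ for the orthogonal complement of $u'$ in $E$, we have $r_F(\cU[u'])\le r-1\le\dim F$. So $\cU[u]\in\cC_{r-1}$ by the induction hypothesis.
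\end{proof}

\begin{lemma}\label{lem:induced}
For every direction $u$ we have $\ell(u)\le2\big(\lambda(\cU[u])+\rho\big)$.
\end{lemma}

\begin{proof}
The $\cU[u]$-process on $u^\perp$ involves only sites of $u^\perp$. Suppose that it infects $y\in u^\perp\cap Q_{m-\rho}$ using the rule $X\cap u^\perp$. The remaining sites of $y+X$ lie in $\bbH_u\cap Q_m$. Thus, if the $\cU[u]$-process started from $A$ infects the origin within $Q_{m-\rho}$, then $0\in[A\cup\bbH_u]^{Q_m}$ for the $\cU$-process. The lemma follows from Definition~\ref{def:lengths}.
\end{proof}

\begin{proposition}\label{prop:tower}
If $r\ge1$ and $\cU\in\cC_r\setminus\cC_0$, then $\lambda(\cU)\le\exp_{(r-1)}(q^{-O(1)})$. If $r\ge2$ and $d\geq2$, then the same bound holds for $\trel$.
\end{proposition}

\begin{proof}
If $r=1$ then $\cU$ is supercritical, and the claim is~\eqref{eq:lambda1}. If $d=1$, then every member of $\cC_r\setminus\cC_0$ has an unstable direction, by the argument below, and is again supercritical. So let $r,d\ge2$, and proceed by induction on $r$.

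By Lemma~\ref{lem:rational}, applied to $\{u:\cU[u]\notin\cC_{r-1}\}$, we may assume that the vector $w$ in~\eqref{eq:class} lies in $\Z^d$. Choose $u$ with $\ip uw>0$ that is not orthogonal to any site of any rule. If $u$ were stable, then $\cU[u]$ would have no rules, contradicting~\eqref{eq:class}. So $u$ is unstable, and Theorem~\ref{thm:main} applies.

There are only finitely many distinct families $\cU[u]$. Those with $\ip uw>0$ either contain the empty rule, in which case their decay length is $1$, or are covered by the induction hypothesis. By Lemma~\ref{lem:induced},
\[
\ell_w\le\exp_{(r-2)}\big(q^{-O(1)}\big).
\]
Theorem~\ref{thm:main} now gives both bounds.
\end{proof}

The upper bounds in Theorem~\ref{thm:crit} follow from Lemma~\ref{lem:class}, Proposition~\ref{prop:tower} and~\eqref{eq:tau}.

\begin{remark}
By the union bound, a $q$-random set infects the whole torus $\Z_n^d$ with high probability when $n$ is large and $n\ge\lambda(\cU)^2$. Proposition~\ref{prop:tower} therefore gives $p_c(\Z_n^d,\cU)\le(\log_{(r-1)}n)^{-c}$ whenever $r=r(\cU)\le d$. This is a new proof of the main theorem of~\cite{BBMSupper}.
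\end{remark}

\subsection{The lower bound}

This bound is stated in~\cite[Section 1.1]{BBMSlower}, where its deduction is left to the reader. We give a short derivation from Theorem~\ref{thm:BBMS}.

Set $t=\Et$. Consider the torus $\Z_n^d$, and let $k=\lfloor n/(3\rho)\rfloor$. The probability that a given site is uninfected after $k$ steps is the same on the torus as on $\Z^d$. A random set of density $(d+1)q$ can be coupled to contain $d+1$ independent random sets of density $q$. By Lemma~\ref{lem:speed}, the probability that it fails to infect the torus is therefore at most
\[
n^d\,(Ct/k)^{d+1}\le C't^{d+1}/n.
\]
Hence $p_c(\Z_n^d,\cU)\le(d+1)q$ for $n=\lceil2C't^{d+1}\rceil$. By~\eqref{eq:poly}, this $n$ tends to infinity as $q\to0$, and so Theorem~\ref{thm:BBMS} gives
\[
\log_{(r-1)}n\ge q^{-1/(d-1)+o(1)}.
\]
Since $r\ge2$, it follows that $qt\ge\exp_{(r-1)}(q^{-1/d})$ for small $q$. By~\eqref{eq:tau}, this is a lower bound on both $\Et$ and $\trel$. \qed

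\appendix
\section{}

\subsection{Proof of Lemma~\ref{lem:speed}}

Run the stationary KCM, and let $A$ be its initial set of empty sites. Suppose that $j\ge1$, and that a site $x\notin A_j$ becomes empty. When this first happens, the clock at $x$ rings and some set $x+X$ is empty. This set contains a site outside $A_{j-1}$, which must have become empty earlier.

So if $0\notin A_k$ and $\tau_0\le t$, there are sites $x_1,\dots,x_k=0$, with consecutive differences in $Q_\rho$, whose clocks ring in this order before time $t$. The probability of this is at most $(|Q_\rho|t)^k/k!$, which is at most $e^{-k}$ for $t=k/(e^2|Q_\rho|)$. By Markov's inequality,
\[
\bbP(0\notin A_k)\le e^2|Q_\rho|\,\Et/k+e^{-k}.
\]
The lemma follows, since $\Et\ge1-q\ge1/2$. \qed

\subsection{Proof of Lemma~\ref{lem:MT}}

Order $\Z^d$ totally in such a way that $y\prec x$ whenever $y-x\in\bbH_u$. Let $B_x=\{y:y\prec x\}$, and note that $x+\Delta\subset B_x$. Write $f=\sum_Sf_S$, where $S$ ranges over finitely many finite sets and $f_S$ is a multiple of $\prod_{y\in S}(\omega_y-1+q)$. These terms are orthogonal in $L^2(\mu)$, and $\mu_B$ removes exactly those with $S\cap B\neq\emptyset$. Define
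\[
g_x=f-\mu_xf,\qquad F_x=\mu_{B_x}(g_x)=\sum_{S:\,\min S=x}f_S,\qquad h_x=\mu_{B_x\setminus(x+\Delta)}(g_x).
\]
Then $\var(f)=\sum_x\mu(F_x^2)$. Since $G+x$ depends only on the sites of $x+\Delta$,
\[
F_x=\mu_{B_x}\big(\id_{G+x}\,g_x\big)+\mu_{x+\Delta}\big((1-\id_{G+x})\,h_x\big).
\]
We apply Jensen's inequality to the first term and Cauchy--Schwarz to the second. As $G+x$ does not depend on $\omega_x$, this gives
\[
\mu(F_x^2)\le2\mu\big(\id_{G+x}\var_x(f)\big)+2\mu(G^c)\,\mu(h_x^2).
\]
Every set $S$ that contributes to $h_x$ contains $x$ and satisfies $S\cap B_x\subset x+\Delta$. Its minimum therefore lies in $x+(\Delta\cup\{0\})$, and so $\sum_x\mu(h_x^2)\le(|\Delta|+1)\var(f)$. Summing over $x$, we obtain
\[
\var(f)\le2\sum_x\mu\big(\id_{G+x}\var_x(f)\big)+\tfrac12\var(f),
\]
which proves the lemma. \qed

\begin{thebibliography}{99}

\bibitem{BBMSlower} P.~Balister, B.~Bollob\'as, R.~Morris and P.~Smith, \emph{Universality for monotone cellular automata}, arXiv:2203.13806.

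\bibitem{BBMSupper} P.~Balister, B.~Bollob\'as, R.~Morris and P.~Smith, \emph{The critical length for growing a droplet}, arXiv:2203.13808.

\bibitem{BBMSsub} P.~Balister, B.~Bollob\'as, R.~Morris and P.~Smith, \emph{Subcritical monotone cellular automata}, arXiv:2203.01917.

\bibitem{Ben} C.~H.~Bennett, \emph{Time/space trade-offs for reversible computation}, SIAM J. Comput. \textbf{18} (1989), 766--776.

\bibitem{BDMS} B.~Bollob\'as, H.~Duminil-Copin, R.~Morris and P.~Smith, \emph{Universality for two-dimensional critical cellular automata}, Proc. London Math. Soc. \textbf{126} (2023), 620--703.

\bibitem{BSU} B.~Bollob\'as, P.~Smith and A.~Uzzell, \emph{Monotone cellular automata in a random environment}, Combin. Probab. Comput. \textbf{24} (2015), 687--722.

\bibitem{CMRT} N.~Cancrini, F.~Martinelli, C.~Roberto and C.~Toninelli, \emph{Kinetically constrained spin models}, Probab. Theory Related Fields \textbf{140} (2008), 459--504.

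\bibitem{CMRT2} N.~Cancrini, F.~Martinelli, C.~Roberto and C.~Toninelli, \emph{Facilitated spin models: recent and new results}, Lecture Notes in Math. \textbf{1970}, Springer, 2009, 307--340.

\bibitem{CFM} P.~Chleboun, A.~Faggionato and F.~Martinelli, \emph{Relaxation to equilibrium of generalized East processes on $\Z^d$: renormalization group analysis and energy-entropy competition}, Ann. Probab. \textbf{44} (2016), 1817--1863.

\bibitem{CDG} F.~Chung, P.~Diaconis and R.~Graham, \emph{Combinatorics for the East model}, Adv. Appl. Math. \textbf{27} (2001), 192--206.

\bibitem{Har} I.~Hartarsky, \emph{Refined universality for critical KCM: upper bounds}, arXiv:2104.02329.

\bibitem{HM} I.~Hartarsky and L.~Mar\^ech\'e, \emph{Refined universality for critical KCM: lower bounds}, arXiv:2011.06952.

\bibitem{HMaT} I.~Hartarsky, L.~Mar\^ech\'e and C.~Toninelli, \emph{Universality for critical KCM: infinite number of stable directions}, Probab. Theory Related Fields \textbf{178} (2020), 289--326.

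\bibitem{HMT1} I.~Hartarsky, F.~Martinelli and C.~Toninelli, \emph{Universality for critical KCM: finite number of stable directions}, arXiv:1910.06782.

\bibitem{HMT2} I.~Hartarsky, F.~Martinelli and C.~Toninelli, \emph{Sharp threshold for the FA-2f kinetically constrained model}, arXiv:2012.02557.

\bibitem{HS} I.~Hartarsky and R.~Szab\'o, \emph{Subcritical bootstrap percolation via Toom contours}, Electron. Commun. Probab. \textbf{27} (2022).

\bibitem{HT} I.~Hartarsky and C.~Toninelli, \emph{Kinetically constrained models}, SpringerBriefs in Mathematical Physics \textbf{53}, Springer; arXiv:2412.13634.

\bibitem{Mar} L.~Mar\^ech\'e, \emph{Combinatorics for general kinetically constrained spin models}, SIAM J. Discrete Math. \textbf{34} (2020); arXiv:1707.06924.

\bibitem{MaMaT} L.~Mar\^ech\'e, F.~Martinelli and C.~Toninelli, \emph{Exact asymptotics for Duarte and supercritical rooted kinetically constrained models}, Ann. Probab. \textbf{48} (2020), 317--342.

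\bibitem{MMT} F.~Martinelli, R.~Morris and C.~Toninelli, \emph{Universality results for kinetically constrained spin models in two dimensions}, Comm. Math. Phys. \textbf{369} (2019), 761--809.

\bibitem{MT} F.~Martinelli and C.~Toninelli, \emph{Towards a universality picture for the relaxation to equilibrium of kinetically constrained models}, Ann. Probab. \textbf{47} (2019), 324--361.

\bibitem{Mor} R.~Morris, \emph{Bootstrap percolation, and other automata}, European J. Combin. \textbf{66} (2017), 250--263.

\bibitem{Sch} R.~H.~Schonmann, \emph{On the behavior of some cellular automata related to bootstrap percolation}, Ann. Probab. \textbf{20} (1992), 174--193.

\end{thebibliography}

\end{document}
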